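\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\newcommand{\G}{\mathsf G}
\newcommand{\HH}{\mathsf H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[The least number of automorphisms of a finite $p$-group]{The least number of automorphisms\\ of a finite $p$-group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the least number of automorphisms of a group of order $p^n$ is $p^{\Theta(n^{3/4})}$, with constants independent of the prime $p$. Moreover, for large $n$, every $p^a$ with $27n^{3/4}\leq a\leq n$ is the exact number of automorphisms of some group of order $p^n$. In particular, $|\Aut(G)|=|G|$ occurs among $p$-groups for every prime $p$. We also show that the largest order of a finite group with at most $N$ automorphisms is $N^{(1/2+o(1))\log_3N}$.
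\end{abstract}
\thanks{\textit{MSC2020:} Primary 20D45; Secondary 20D15, 20J06.}
\thanks{\textit{Key words:} finite $p$-group; automorphism group; Schur multiplier; Ledermann--Neumann theorem.}

\maketitle

\section{Introduction}

The problem of bounding a finite group $G$ in terms of its automorphism group goes back to Ledermann and Neumann \cite{LN}. They bounded $|G|$ by a function of $|\Aut(G)|$, and the $p$-part $|G|_p$ by a function of $|\Aut(G)|_p$; see \cite{Sam} for the history. Green \cite{Green} then bounded $\log_p|G|_p$ by a quadratic function of $\log_p|\Aut(G)|_p$. Later estimates for $p$-groups remained quadratic. For example, Burmester and Exarchakos \cite{BE} obtained
\begin{equation}\label{eq:BE}
|\Aut(G)|_p\geq p^{\lfloor\sqrt{7n}\rfloor}\qquad\text{when } |G|=p^n,\ n\geq252.
\end{equation}

Much stronger bounds were once expected. However, Bray and Wilson \cite{BW} disproved the inequality $|\Aut(G)|\geq\varphi(|G|)$, where $\varphi$ is Euler's function. Gonz\'alez-S\'anchez and Jaikin-Zapirain \cite{GJ} showed that $|\Aut(G)|/|G|$ can be arbitrarily small even for $p$-groups. They asked whether $|\Aut(G)|\geq\varphi(|G|)^\alpha$ holds with a fixed $\alpha>0$. This is Problem~20.26 in \cite{Kou}, where it is posed both for all finite groups and for nilpotent ones. MacHale's Problem~16.63 in the same collection asks for a nontrivial $p$-group of odd order with $|\Aut(G)|=|G|$.

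The closest earlier work is that of Gan, Omirov and Ruan \cite{GOR}, who treat both problems for primes $p\geq7$. They construct a group with $|G|=|\Aut(G)|=p^{7621}$, and they report an earlier computer-assisted candidate due to Kriebel. They also state that for each $\alpha>0$ some $p$-group satisfies $|\Aut(G)|<\varphi(|G|)^\alpha$, deferring the end of the proof to a separate paper. These results omit the primes $2$, $3$ and $5$, and they leave a gap between $\sqrt n$ and $o(n)$ in the following question.

\begin{question}\label{que}
Let $\mu_p(n)$ be the minimum of $\log_p|\Aut(G)|$ over all groups $G$ of order $p^n$. How fast does $\mu_p(n)$ grow?
\end{question}

We determine the order of growth for every prime. Our first theorem prescribes the orders of a group and of its automorphism group at the same time.

\begin{theorem}\label{thm:exist}
There is an absolute constant $n_0$ such that, for every prime $p$ and all integers $n,a$ with $n\geq n_0$ and $27n^{3/4}\leq a\leq n$, some group $G$ satisfies
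\[
|G|=p^n,\qquad |\Aut(G)|=p^a.
\]
In addition, for every odd prime $p$ there is a group with $|G|=|\Aut(G)|=p^{2097}$.
\end{theorem}

The choices $a=n$ and $a=\lceil27n^{3/4}\rceil$ extend the two results of \cite{GOR} to all primes and all large orders $p^n$. The second theorem improves \eqref{eq:BE} for large $n$ and shows that the exponent $3/4$ is optimal.

\begin{theorem}\label{thm:lower}
Let $p$ be a prime, let $G$ be a group of order $p^n$ with $n\geq2$, and let $|\Aut(G)|_p=p^a$. Then
\[
n\leq3a^{4/3}+3a.
\]
\end{theorem}

Since $6^{3/4}<4$, the two theorems answer Question~\ref{que} as follows:
\[
\tfrac14\,n^{3/4}\leq\mu_p(n)\leq\lceil27n^{3/4}\rceil
\qquad\text{for all primes $p$ and all $n\geq n_0$.}
\]
We have not optimized the two constants, and we do not know whether $\mu_p(n)/n^{3/4}$ converges.

Our last theorem gives the correct replacement for the inequality of Problem~20.26 in both classes of groups. For arbitrary finite groups the leading constant is determined as well.

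\begin{theorem}\label{thm:all}
Let $F(N)$, respectively $F_{\rm nil}(N)$, be the largest order of a finite group, respectively a finite nilpotent group, with at most $N$ automorphisms. As $N\to\infty$,
\[
\log F_{\rm nil}(N)=\Theta\bigl((\log N)^{4/3}\bigr),
\qquad
\log_3F(N)\sim\tfrac12(\log_3N)^2.
\]
\end{theorem}

Several ingredients come from earlier work. Our examples are modelled on perfect Lie algebras $\mathfrak{sl}_2\ltimes\mathcal N$ with nonzero center, whose relevance was discovered in \cite{GJ}. From \cite{GOR} we take two ideas: joining pairs of copies of a module by central elements, and twisting an extension to remove automorphisms of order prime to $p$. Encoding a graph in a group of class two is a classical device; see \cite{HL}. We work directly with finite groups instead of Lie lattices, which allows an exact count at every prime. The lower bounds combine central automorphisms with the Schur multiplier, as in \cite{LN,Green}. The new ingredient there is Proposition~\ref{prop:mult}, which shows that a multiplier cannot have many cyclic factors of large order.

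In Section~\ref{sec2} we attach a $p$-group to a weighted graph, and in Section~\ref{sec3} we count its automorphisms (Theorem~\ref{thm:count}). Section~\ref{sec4} deduces Theorem~\ref{thm:exist}. Sections~\ref{sec5} and~\ref{sec6} contain the proofs of Theorems~\ref{thm:lower} and~\ref{thm:all}. The classification of finite simple groups enters only through Lemma~\ref{lem:two}, which is needed for the exact constant in Theorem~\ref{thm:all}.

\section{Construction of $p$-groups from weighted graphs}\label{sec2}

In this section we define a group of class two on which a Sylow $p$-subgroup of $\SL_2(\Z/p^m\Z)$ acts, and we study the semidirect product. Throughout, $p$ is an arbitrary prime and $m\geq4$.

\subsection{The acting group}
Put $R=\Z/p^m\Z$, and let $V=R^2$ be the module of column vectors, with the form $\langle u,u'\rangle=\det(u,u')$. Let $\chi(u)\in\{0,\ldots,p-1\}$ be the residue modulo $p$ of the second coordinate of $u$.

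Let $\widehat T\leq\GL_2(R)$ consist of the matrices that are upper unitriangular modulo $p$, and put $T=\widehat T\cap\SL_2(R)$. Then
\[
|\widehat T|=p^{4m-3},\qquad |T|=p^{3m-2},\qquad \chi(gu)=\chi(u)\quad(g\in\widehat T).
\]
Define $\tau$ by $|T/T'|=p^\tau$.

\begin{lemma}\label{lem:T}
The exponent of $T/T'$ divides $p^3$, and $2\leq\tau\leq6$. If $p$ is odd, then $\tau=2$. If $p=2$, then $\tau$ is independent of $m$ for large $m$. Moreover, $|C_V(T)|=|V/[V,T]|=p$.
\end{lemma}

\begin{proof}
Put
\[
x(\xi)=\begin{pmatrix}1&\xi\\0&1\end{pmatrix},\qquad
y(\eta)=\begin{pmatrix}1&0\\\eta&1\end{pmatrix},\qquad
h(\lambda)=\begin{pmatrix}\lambda&0\\0&\lambda^{-1}\end{pmatrix}.
\]
An element of $T$ with upper left entry $\lambda$ has the form $y(\eta)h(\lambda)x(\xi)$ with $\eta\in pR$. For $\lambda\in1+pR$, applying this to $x(1)y(\lambda-1)$ shows that $h(\lambda)\in\langle x(1),y(p)\rangle$. Thus $x(1)$ and $y(p)$ generate $T$.

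Each of these generators is conjugate under $h(1+p)^{\pm1}$ to its $(1+p)^2$-th power. Hence $p(p+2)$ annihilates $T/T'$, whose exponent therefore divides $p$ for odd $p$ and divides $8$ for $p=2$. As $T$ is not cyclic, the bounds on $\tau$ follow. Reduction from $m+1$ to $m$ maps generators to generators, so $\tau$ is nondecreasing in $m$ and hence eventually constant.

Finally, $x(1)-1$ and $y(p)-1$ send $(u_1,u_2)$ to $(u_2,0)$ and $(0,pu_1)$, respectively. Therefore $C_V(T)=p^{m-1}R\oplus0$ and $[V,T]=R\oplus pR$.
\end{proof}

\subsection{The graph and the associated extension}
Let $w\geq8$. We consider graphs $\Gamma$ on the vertex set $\Z/w\Z$ with two kinds of oriented, weighted edges:
\begin{itemize}
\item all the $w$ \emph{cycle edges} $e=(i,i+1)$, each of weight $m_e=m$;
\item any set of $s$ \emph{chords} $e=(i,j)$, where $i<j$ are multiples of $4$ in $\{1,\ldots,w\}$, with integer weights $3\leq m_e\leq m-1$.
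\end{itemize}
Thus $s$ can be any integer with $0\leq s\leq\binom{\lfloor w/4\rfloor}2$. Distances between vertices are measured along the cycle. Distinct endpoints of chords are at distance at least $4$.

\begin{lemma}\label{lem:graph}
For distinct vertices $i,j$, there is $l\in\{i-1,i+1\}$ which is neither equal nor joined to $j$.
\end{lemma}

\begin{proof}
Vertices at distance $2$ or $3$ are not joined. If $j\in\{i+1,i+2\}$, take $l=i-1$. If $j\in\{i-1,i-2\}$, take $l=i+1$. Otherwise $j$ can be joined to $i\pm1$ only by chords, and $i-1$ and $i+1$ cannot both be endpoints of chords.
\end{proof}

\begin{construction}\label{con}
Let $A=\bigoplus_{i\in\Z/w\Z}V_i$ be a sum of copies of $V$, with the diagonal action of $T$. Let $C=\bigoplus_e\langle c_e\rangle$, where $e$ runs over the edges of $\Gamma$ and $c_e$ has order $p^{m_e}$. Abbreviate $c_{(i,i+1)}$ to $c_i$, and put
\[
f_0=c_0+c_1,\qquad f_i=c_i\quad(i\neq0).
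\]
Define perfect $T$-invariant bilinear forms $b_e\colon V\times V\to R$ by
\[
b_e(u,u')=\begin{cases}
\langle u,u'\rangle+p^{m-1}\chi(u)\chi(u'),&e=(0,1),\\
\langle u,u'\rangle,&\text{otherwise}.
\end{cases}
\]
The function $\kappa(u,u')=\bigl(\chi(u)+\chi(u')-\chi(u+u')\bigr)/p$ is a symmetric, $\widehat T$-invariant, integer-valued $2$-cocycle on $V$. Hence
\[
\beta(v,v')=\sum_{e=(i,j)}b_e(v_i,v'_j)c_e+\sum_i\kappa(v_i,v_i')f_i
\]
is a normalized $T$-invariant $2$-cocycle $A\times A\to C$. Let $\HH$ be the set $A\times C$ with multiplication
\[
(v,c)(v',c')=(v+v',\,c+c'+\beta(v,v')).
\]
The group $T$ acts on $\HH$ by $t(v,c)=(tv,c)$, and we set $\G=\HH\rtimes T$.
\end{construction}

We regard $C$ as a central subgroup of $\G$. The commutator of $(v,c)$ and $(v',c')$ is
\begin{equation}\label{eq:B}
B(v,v')=\sum_{e=(i,j)}\bigl(b_e(v_i,v_j')-b_e(v_i',v_j)\bigr)c_e.
\end{equation}
The bilinear part of $\beta$ vanishes on $V_i\times V_i$, so a telescoping sum gives
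\begin{equation}\label{eq:power}
(u,c)^{p^m}=\sum_{k=0}^{p^m-1}\kappa(ku,u)f_i=p^{m-1}\chi(u)f_i
\qquad(u\in V_i,\ c\in C).
\end{equation}

\begin{proposition}\label{prop:structure}
We have $Z(\G)=\HH'=C$ and $\G/\G'\cong(\Z/p\Z)^w\times T/T'$. The subgroup $\HH$ is characteristic in $\G$.
\end{proposition}

\begin{proof}
For an edge $e=(i,j)$ we have $B(V_i,V_j)=\langle c_e\rangle$, so $\HH'=C$. Consequently $\G/\G'\cong A/[A,T]\times T/T'$, and Lemma~\ref{lem:T} applies.

A central element of $\G$ lies in $\HH$, since $T$ is faithful on $A$. If $v_i\neq0$, then the $c_i$-coordinate of $B(v,u)$ is nonzero for some $u\in V_{i+1}$. Hence $Z(\G)=C$.

Let $D$ be an abelian subgroup of $\G/C=A\rtimes T$ whose image $S$ in $T$ is nontrivial, and put $U=C_V(S)$, so that $U\neq V$. Then $|D\cap A|\leq|U|^w$. The map $t\mapsto t-1$ injects $S$ into $\Hom(V/U,V)$, which has order $|V/U|^2$. Therefore
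\[
|D|\leq|U|^w|V/U|^2<|A|.
\]
Thus $A$ is the only abelian subgroup of its order in $\G/Z(\G)$, and $\HH$ is characteristic.
\end{proof}

\section{The automorphism group of $\G$}\label{sec3}

In this section we compute $|\Aut(\G)|$. By Proposition~\ref{prop:structure}, each $\alpha\in\Aut(\G)$ induces automorphisms $\phi$ of $A$ and $\gamma$ of $C$, and these satisfy
\begin{equation}\label{eq:compat}
B(\phi v,\phi v')=\gamma B(v,v').
\end{equation}
We determine first the image and then the kernel of the homomorphism $\alpha\mapsto\phi$.

\subsection{The induced action on $A$}

\begin{lemma}\label{lem:blocks}
There is a symmetry $\sigma$ of the $w$-cycle such that $\phi(V_i)=V_{\sigma(i)}$ for all $i$.
\end{lemma}

\begin{proof}
We first work modulo $p$. Put $\bar A=A/pA$ and $\bar C=C/\{c:p^{m-1}c=0\}$. The chords have weight less than $m$, so the elements $\bar c_i$ form an $\F_p$-basis of $\bar C$. The map $B$ induces $\bar B\colon\bar A\times\bar A\to\bar C$, and \eqref{eq:compat} shows that $\dim\bar B(v,\bar A)$ is invariant under $\phi$.

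Let $0\neq v\in\bar A$, let $I=\{i:v_i\neq0\}$, and put $E_l=\bar B(v,\bar V_l)$. For $u\in\bar V_l$ we have
\[
\bar B(v,u)=\langle v_{l-1},u\rangle\bar c_{l-1}-\langle u,v_{l+1}\rangle\bar c_l.
\]
Thus the coordinates that do not vanish on $E_l$ are those of the cycle edges joining $l$ to a neighbor in $I$. There are three cases.
\begin{itemize}
\item If $I=\{i\}$, then $\bar B(v,\bar A)=\langle\bar c_{i-1},\bar c_i\rangle$ has dimension $2$.
\item If $i,i+1\in I$, then $E_{i-1}$ and $E_{i+2}$ are nonzero subspaces of $\langle\bar c_{i-2},\bar c_{i-1}\rangle$ and $\langle\bar c_{i+1},\bar c_{i+2}\rangle$, while the $\bar c_i$-coordinate does not vanish on $E_{i+1}$. The dimension is at least $3$.
\item If $|I|\geq2$ and $I$ contains no two consecutive vertices, then at least three vertices $l\notin I$ are adjacent to $I$ on the cycle. The corresponding spaces $E_l$ are nonzero and have disjoint supports. Again the dimension is at least $3$.
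\end{itemize}
Hence $\phi$ preserves $\bigcup_i\bar V_i$. A subspace contained in this union lies in a single $\bar V_i$, so $\phi(\bar V_i)=\bar V_{\sigma(i)}$ for a permutation $\sigma$. Since $\bar B(\bar V_i,\bar V_j)\neq0$ exactly when $j=i\pm1$, this permutation is a symmetry of the cycle.

Now let $\phi_{ij}\colon V_j\to V_{\sigma(i)}$ be the components of $\phi$. Each $\phi_{ii}$ is invertible, and $\phi_{ij}\equiv0\pmod p$ for $i\neq j$. Suppose that $\phi_{ij}\equiv0\pmod{p^k}$ for all $i\neq j$, where $k\geq1$.

Fix $i\neq j$ and choose $l$ as in Lemma~\ref{lem:graph}. For $u\in V_j$ and $u'\in V_l$ we have $B(u,u')=0$, and hence $B(\phi u,\phi u')=0$. The coordinate of the cycle edge $e$ joining $\sigma(i)$ and $\sigma(l)$ gives
\[
b(\phi_{ij}u,\phi_{ll}u')=b(\phi_{il}u',\phi_{lj}u)\in p^{2k}R,
\]
where $b$ is $b_e$ or its transpose. As $b$ is perfect and $\phi_{ll}$ is invertible, it follows that $\phi_{ij}\equiv0\pmod{p^{2k}}$. By iteration, $\phi_{ij}=0$ whenever $i\neq j$.
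\end{proof}

\begin{proposition}\label{prop:image}
The automorphisms of $A$ induced by $\Aut(\G)$ are exactly the maps
\begin{equation}\label{eq:phi}
(v_i)_i\longmapsto(\mu_igv_i)_i,\qquad g\in\widehat T,\quad\mu_i\in1+pR,\quad\mu_1=1.
\end{equation}
Their number is $p^{4m-3+(m-1)(w-1)}$.
\end{proposition}

\begin{proof}
Let $\alpha\in\Aut(\G)$. By Lemma~\ref{lem:blocks} and \eqref{eq:compat}, the map $\gamma$ permutes the groups $\langle c_i\rangle$ as $\sigma$ permutes the cycle edges. Equation~\eqref{eq:power} gives
\begin{equation}\label{eq:power2}
p^{m-1}\chi(u)\gamma(f_i)=p^{m-1}\chi(\phi u)f_{\sigma(i)}\qquad(u\in V_i).
\end{equation}
For $i=0$ and $\chi(u)=1$, the left side is supported on exactly two edges, namely the images of $\{0,1\}$ and $\{1,2\}$. Only $f_0$ involves two edges, so $\sigma$ fixes $0$ and preserves this pair of edges. Hence $\sigma=1$.

Let $g_i\in\GL_2(R)$ be the restriction of $\phi$ to $V_i$, and write $\gamma(c_i)=\gamma_ic_i$. For $i\neq0$, equation~\eqref{eq:compat} yields
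\[
\langle g_iu,g_{i+1}u'\rangle=\gamma_i\langle u,u'\rangle=\gamma_i(\det g_i)^{-1}\langle g_iu,g_iu'\rangle,
\]
so $g_{i+1}$ is a scalar multiple of $g_i$. Thus $g_i=\mu_ig$ for all $i$, where $g=g_1$ and $\mu_i\in R^\times$. Reducing \eqref{eq:compat} modulo $p$, we find
\begin{equation}\label{eq:gamma}
\gamma_i\equiv\mu_i\mu_{i+1}\det g\pmod p\qquad\text{for all }i.
\end{equation}

For $e=(0,1)$ we have $\mu_0b_e(gu,gu')=\gamma_0b_e(u,u')$. Setting $u=u'$ gives
\[
\mu_0\chi(gu)^2\equiv\gamma_0\chi(u)^2\pmod p.
\]
Hence $g$ is upper triangular modulo $p$, say with diagonal $(\lambda,\nu)$, and $\gamma_0\equiv\mu_0\nu^2$. Comparison with \eqref{eq:gamma} gives $\lambda\equiv\nu$.

The $c_i$-coordinate of \eqref{eq:power2} shows that $\gamma_i\equiv\mu_i\nu$. By \eqref{eq:gamma}, we obtain $\mu_{i+1}\nu\equiv1$ for all $i$. Since $\mu_1=1$, all of $\lambda,\nu,\mu_i$ are congruent to $1$ modulo $p$. Thus $\phi$ has the form \eqref{eq:phi}.

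Conversely, let $\phi$ be given by \eqref{eq:phi}. Define $\gamma(c_e)=\mu_i\mu_j(\det g)c_e$ for $e=(i,j)$. Then $\gamma(f_i)=f_i+pz_i$ for some $z_i\in C$. Putting $\theta(v)=\sum_i\chi(v_i)z_i$, we have
\[
\gamma\beta(v,v')-\beta(\phi v,\phi v')=\sum_ip\kappa(v_i,v_i')z_i=\theta(v)+\theta(v')-\theta(v+v').
\]
Therefore $(v,c)\mapsto(\phi v,\gamma c+\theta(v))$ is an automorphism of $\HH$. As $\theta$ is $T$-invariant, it extends to $\G$ by $t\mapsto gtg^{-1}$ for $t\in T$.
\end{proof}

\subsection{The kernel of the action}

\begin{proposition}\label{prop:kernel}
The number of automorphisms of $\G$ acting trivially on $A$ is $p^{(2m-1)w+(w+\tau)(w+s)}$.
\end{proposition}

\begin{proof}
Let $\alpha$ be such an automorphism. It fixes $C=\HH'$ pointwise, so $\alpha(v,c)=(v,c+\theta(v))$ with $\theta\in\Hom(A,C)$. Since $T$ is faithful on $A$, we have $\alpha(t)=h_tt$ with $h_t\in\HH$ for every $t\in T$. Let $\delta(t)$ be the image of $h_t$ in $A$. Applying $\alpha$ to $t(t^{-1}v,0)t^{-1}=(v,0)$ gives
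\begin{equation}\label{eq:delta}
B(\delta(t),v)=\theta(v)-\theta(t^{-1}v).
\end{equation}

Let $e=(i,i+1)$. Since $b_e$ is perfect, there is $u_i\in V$ such that the $c_i$-coordinate of $\theta(v)$ equals $b_e(u_i,v)$ for all $v\in V_{i+1}$. For these $v$, the $c_i$-coordinate of \eqref{eq:delta} reads
\[
b_e(\delta(t)_i,v)=b_e(u_i-tu_i,v).
\]
Thus $\delta(t)=u-tu$, where $u=(u_i)_i$. In other words, $\alpha$ acts on $\G/C$ as conjugation by $u\in A$. All these conjugations occur, and there are $|A/C_A(T)|=p^{(2m-1)w}$ of them by Lemma~\ref{lem:T}.

It remains to count the automorphisms that are trivial on $\G/C$. As $C\leq Z(\G)\cap\G'$, they are precisely the maps $x\mapsto xf(x)$ with $f\in\Hom(\G/\G',C)$. The group $\G/\G'$ has order $p^{w+\tau}$ and exponent dividing $p^3$, while $C$ is a sum of $w+s$ cyclic groups of order at least $p^3$. Hence there are $p^{(w+\tau)(w+s)}$ such maps.
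\end{proof}

Multiplying the numbers in Propositions~\ref{prop:image} and~\ref{prop:kernel}, and using $|\G|=|A||C||T|$, we obtain the following result.

\begin{theorem}\label{thm:count}
The group $\G$ of Construction~\textup{\ref{con}} satisfies
\begin{align}
\log_p|\G|&=3m(w+1)-2+\sum_{e\ \mathrm{chord}}m_e,\label{eq:n}\\
\log_p|\Aut(\G)|&=(3m-2)(w+1)+(w+\tau)(w+s).\label{eq:a}
\end{align}
\end{theorem}

\section{Application to groups with prescribed orders}\label{sec4}

The weights of the chords appear in \eqref{eq:n} but not in \eqref{eq:a}. We can therefore fix the number of automorphisms first and adjust the order of the group afterwards.

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Let $\tau=2$ if $p$ is odd, and let $\tau$ be the eventual value from Lemma~\ref{lem:T} if $p=2$. The hypotheses give
\begin{equation}\label{eq:range}
a\leq n\leq a^{4/3}/81,
\end{equation}
so $a$ is large when $n_0$ is large. All estimates below are for $a\to\infty$ and are uniform in $p$.

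Choose $w$ with $w+\tau\equiv1\pmod{30}$ and $|w-2a^{1/3}|\leq30$. Since $1\leq\tau-1\leq5$, the integers $w+\tau$ and $3(w+1)$ are coprime. Hence there is an integer $m$ such that
\[
\bigl|m-\tfrac2{15}a^{2/3}\bigr|\leq w+\tau,\qquad(3m-2)(w+1)\equiv a\pmod{w+\tau}.
\]
Let $s$ be the integer for which the right side of \eqref{eq:a} equals $a$. As $(3m-2)(w+1)\sim\frac45a$, we have
\[
s\sim\tfrac1{10}a^{2/3},\qquad\text{whereas}\qquad\binom{\lfloor w/4\rfloor}2\sim\tfrac18a^{2/3}.
\]
Thus we can choose $s$ chords, and $|\Aut(\G)|=p^a$ for every choice of their weights.

As the weights vary between $3$ and $m-1$, the right side of \eqref{eq:n} takes every integer value from
\[
3m(w+1)-2+3s\sim\tfrac45a
\quad\text{to}\quad
3m(w+1)-2+(m-1)s\sim\tfrac1{75}a^{4/3}.
\]
By \eqref{eq:range}, this interval contains $n$.

For the last assertion, let $p$ be odd, and take $w=8$, $m=75$ and the single chord $(4,8)$ of weight $74$. Then \eqref{eq:n} gives $2025-2+74=2097$, and \eqref{eq:a} gives $2007+90=2097$.
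\end{proof}

\section{A lower bound for finite $p$-groups}\label{sec5}

In this section we show that no family of $p$-groups has a smaller exponent than $3/4$. We write $d(X)$ for the least number of generators of a finite group $X$, and $H_2(X)=H_2(X,\Z)$ for its Schur multiplier.

We use three standard facts from \cite{Brown}.
\begin{enumerate}
\item[(H1)] The group $Z(X)\cap X'$ is a quotient of $H_2(X/Z(X))$.
\item[(H2)] If $X_0\leq X$, then the image of $H_2(X_0)$ in $H_2(X)$ contains $|X:X_0|\,H_2(X)$.
\item[(H3)] If $N\trianglelefteq X$, then the Lyndon--Hochschild--Serre spectral sequence gives subgroups $F_0\leq F_1\leq H_2(X)$ as follows. The group $F_0$ is the image of $H_2(N)$, and is a quotient of the coinvariants $H_2(N)_X$. The group $F_1/F_0$ is a section of $H_1(X/N,N/N')$. The group $H_2(X)/F_1$ embeds in $H_2(X/N)$.
\end{enumerate}

\subsection{Elements of large order in the Schur multiplier}
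We begin with two well-known estimates.

\begin{lemma}\label{lem:basic}
Let $X$ be a finite $p$-group.
\begin{enumerate}
\item[\rm(a)] We have $|H_2(X)|\leq|X|^{d(X)}$.
\item[\rm(b)] If $X$ has a series of normal subgroups with $i$ elementary abelian factors, then $p^{2i}H_2(X)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A Schur cover $\widetilde X$ is a $p$-group generated by $d=d(X)$ elements $x_1,\ldots,x_d$, and its derived subgroup contains a copy of $H_2(X)$. Every element of $\widetilde X'$ is a product $[g_1,x_1]\cdots[g_d,x_d]$ with $g_j\in\widetilde X$; see \cite[Lemma~1.23]{DDMS}. This product depends only on the images of the $g_j$ in $X$.

(b) If $N\trianglelefteq X$ is elementary abelian, then $p$ annihilates $H_2(N)=\bigwedge^2N$ and $H_1(X/N,N)$. Now apply (H3) and induction on $i$.
\end{proof}

\begin{proposition}\label{prop:mult}
Let $Q$ be a group of order $p^q$, and let $k\geq1$ be an integer. Then there is an integer $E$ such that
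\[
0\leq E\leq\frac{4q}{k+1}+\frac{3k^2}2,\qquad|p^EH_2(Q)|\leq p^{kq}.
\]
\end{proposition}

\begin{proof}
Let $N=\Phi^i(Q)$ be the first term of the Frattini series $Q,\Phi(Q),\Phi(\Phi(Q)),\ldots$ with $d(N)\leq k$. Each of the first $i$ factors has order at least $p^{k+1}$, so $i\leq q/(k+1)$.

Put $M=N/N'$, written additively, and let $X\geq N$ be the kernel of the action of $Q$ on $M/p^2M$. The image of $Q/X$ in $\GL(M/pM)$ is a $p$-group, so it has order at most $p^{k(k-1)/2}$. The kernel of this map injects into $\Hom(M,pM/p^2M)$, which has order at most $p^{k^2}$. Hence
\begin{equation}\label{eq:index}
|Q:X|\leq p^{3k^2/2}.
\end{equation}

We claim that $p^i[M,X]=0$. Let $x\in X$ act on $M$ as $1+\eta$. Then $\eta M\leq p^2M$, so $\eta^jM\leq p^{2(j-1)}\eta M$ for $j\geq1$. Since $x^{p^i}\in N$ acts trivially on $M$, we have
\[
p^i\eta=-\sum_{j=2}^{p^i}\binom{p^i}j\eta^j.
\]
The $p$-adic valuation of $\binom{p^i}j$ is $i-v_p(j)\geq i-(j-1)$. It follows that $p^i\eta M\leq p^{i+1}\eta M$, and hence $p^i\eta M=0$. This proves the claim.

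Consider the exact sequence
\[
H_1(X/N,[M,X])\longrightarrow H_1(X/N,M)\longrightarrow(X/N)^{\rm ab}\otimes M/[M,X].
\]
Both outer terms are annihilated by $p^i$, so the middle term is annihilated by $p^{2i}$. Intersecting the Frattini series with $X$ and applying Lemma~\ref{lem:basic}(b), we also get $p^{2i}H_2(X/N)=0$. By (H3), the group $p^{4i}H_2(X)$ lies in the image of $H_2(N)$.

Define $E$ by $p^E=p^{4i}|Q:X|$. The bound on $E$ follows from \eqref{eq:index}. By (H2), the group $p^EH_2(Q)$ lies in the image of $H_2(N)$, whose order is at most $|N|^k\leq p^{kq}$ by Lemma~\ref{lem:basic}(a).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}
A section of a finite abelian group is isomorphic both to a subgroup and to a quotient. Hence, for finite abelian groups, $|\Hom(X_1,X_2)|$ does not increase when $X_1$ or $X_2$ is replaced by a section. In particular, if $S$ is a section of both groups, then
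\begin{equation}\label{eq:hom}
|S|\leq|\End(S)|\leq|\Hom(X_1,X_2)|.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
If $G$ is elementary abelian, then $a=\binom n2$ and the assertion is clear. Otherwise put
\[
Z=Z(G),\qquad W=Z\cap\Phi(G),\qquad Y=Z\cap G',
\]
so that $Y\leq W$ and $W\neq1$. Write $d=d(G)$, $r=d(Y)$, $|G/Z|=p^q$ and $|Y|=p^y$. The inner automorphisms give $q\leq a$.

For $f\in\Hom(G/G',W)$, the endomorphism $x\mapsto xf(x)$ is the identity modulo $\Phi(G)$, so it is an automorphism. These maps form the kernel of $\Aut(G)\to\Aut(G/W)$, and their number is a power of $p$. Therefore
\[
|\Hom(G/G',W)|\leq p^a.
\]
In particular, $1\leq d\leq a$ and $dr\leq a$. The group $W/Y$ is a section of both $G/G'$ and $W$, so \eqref{eq:hom} gives $|W/Y|\leq p^a$. Also $|Z/W|\leq|G/\Phi(G)|\leq p^a$. Thus $n\leq3a+y$, and it suffices to prove that $y\leq3a^{4/3}$.

By (H1), $Y$ is a quotient of $H_2(G/Z)$. If $d\leq3a^{1/3}$, then Lemma~\ref{lem:basic}(a) gives $y\leq dq\leq3a^{4/3}$.

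Suppose that $d>3a^{1/3}$, so that $r\leq\frac13a^{2/3}$. Apply Proposition~\ref{prop:mult} to $G/Z$ with $k=\lfloor a^{1/3}\rfloor$. Then $E\leq\frac{11}2a^{2/3}$ and, in additive notation, $|p^EY|\leq p^{kq}$. Since $|Y/p^EY|\leq p^{Er}$, we conclude that
\[
y\leq Er+kq\leq\tfrac{11}6a^{4/3}+a^{4/3}<3a^{4/3}.\qedhere
\]
\end{proof}

\section{Application to nilpotent and arbitrary finite groups}\label{sec6}

A nontrivial $p$-group has a quotient of order $p$, which produces the central automorphisms used above. An arbitrary finite group need not have such a quotient. In this section we show that this changes the answer.

\subsection{A family of supersoluble groups}

\begin{proposition}\label{prop:super}
Let $p$ be an odd prime and let $w\geq11$ be odd. There is a group $G$ of order $2p^{\binom w2-1}$ such that $|\Aut(G)|$ divides $2w(p-1)p^w$.
\end{proposition}

\begin{proof}
Let $U$ be an $\F_p$-space with basis $\varepsilon_i$, $i\in\Z/w\Z$. In $\bigwedge^2U$ put
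\[
K_0=\langle\varepsilon_i\wedge\varepsilon_{i+1}:i\in\Z/w\Z\rangle,\qquad
\omega=\sum_i\varepsilon_i\wedge\varepsilon_{i+2},\qquad K=K_0\oplus\langle\omega\rangle.
\]
Let $P=U\times(\bigwedge^2U/K)$, with multiplication
\[
(u,c)(u',c')=(u+u',\,c+c'+\tfrac12u\wedge u').
\]
Set $G=P\rtimes\langle\iota\rangle$, where $\iota(u,c)=(-u,c)$. This group has the stated order.

The involutions of $G$ are the $p^w$ conjugates of $\iota$. An automorphism fixing $\iota$ preserves the set $\{(u,0):u\in U\}$ of elements of $P$ inverted by $\iota$, and this set generates $P$. Such an automorphism is therefore determined by the map $\phi\in\GL(U)$ that it induces on $P/P'$. Moreover, $\phi$ stabilizes the kernel $K$ of the commutator map. It remains to show that the order of the stabilizer of $K$ in $\GL(U)$ divides $2w(p-1)$.

The coordinates of a decomposable element of $\bigwedge^2U$ satisfy
\[
x_{ij}x_{kl}-x_{ik}x_{jl}+x_{il}x_{jk}=0.
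\]
For an element of $\lambda\omega+K_0$, the indices $0,2,5,7$ give $\lambda^2=0$. For an element of $K_0$, the relations say that its support contains no two disjoint edges of the cycle. A vector space is not the union of two proper subspaces, so the same holds for the total support of any subspace of decomposable elements of $K$. The maximal such subspaces are therefore the planes $\Pi_i=\varepsilon_i\wedge\langle\varepsilon_{i-1},\varepsilon_{i+1}\rangle$.

Hence $\phi$ permutes the planes $\Pi_i$, and with them the lines $\langle\varepsilon_i\rangle=\{u:u\wedge\Pi_i=0\}$. The induced permutation is one of the $2w$ symmetries of the cycle. If it is trivial and $\phi(\varepsilon_i)=\lambda_i\varepsilon_i$, then $\phi(\omega)\in K$ forces $\lambda_i\lambda_{i+2}$ to be independent of $i$. Then $\lambda_i=\lambda_{i+4}$ for all $i$, and $\phi$ is scalar because $w$ is odd.
\end{proof}

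\begin{remark}
If $p\nmid w$, then these groups satisfy $|\Aut(G)|_p=p^w$ and $|G|_p=p^{\binom w2-1}$. Thus, for odd $p$, Green's quadratic bound has the right order of growth in the class of all finite groups, in contrast with Theorem~\ref{thm:lower}.
\end{remark}

\subsection{The $2$-part of the multiplier}
We need the following published results.
\begin{enumerate}
\item[(S1)] If $|X|=p^h$, then $|H_2(X)|\leq p^{h(h-1)/2}$ \cite{Green}.
\item[(S2)] For a finite group $X$, the square of the exponent of $H_2(X)$ divides $|X|$ (Schur; see \cite{Kar}).
\item[(S3)] The multiplier of a finite simple group $S$ is generated by at most two elements \cite{Atlas}. By (S2), its order divides $|S|$.
\item[(S4)] If $M$ is a faithful irreducible $\F_pX$-module for a finite group $X$, then $\dim H^1(X,M)<\dim M$ \cite{AG}.
\item[(S5)] If a finite group $X$ has no nontrivial abelian direct factor, then its group of central automorphisms has order $|\Hom(X/X',Z(X))|$ \cite[Theorem~1]{AY}.
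\end{enumerate}

\begin{lemma}\label{lem:two}
Let $Q$ be a finite group with $|Q|_2=2^h$ and with no quotient isomorphic to $(\Z/2\Z)^2$. Then $\log_2|H_2(Q)|_2\leq h^2/4+2h$.
\end{lemma}

\begin{proof}
We use induction on $|Q|$. Let $M$ be a minimal normal subgroup, put $\bar Q=Q/M$, and write $|M|_2=2^v$. By (H3) and the inductive hypothesis, it suffices to show that
\begin{equation}\label{eq:step}
\log_2|H_2(M)_Q|_2+\log_2|H_1(\bar Q,M/M')|_2\leq\tfrac12v(h-v)+2v.
\end{equation}
This is clear if $|M|$ is odd. If $M=S^t$ with $S$ nonabelian simple, then $M/M'=1$ and $H_2(M)=H_2(S)^t$, so (S3) applies.

Now let $M$ be an irreducible $\F_2\bar Q$-module of dimension $v$. Every finite $\F_2\bar Q$-module $U$ satisfies
\begin{equation}\label{eq:homU}
\dim\Hom_{\bar Q}(U,M^*)\leq\dim U.
\end{equation}
Indeed, it is enough to check this for irreducible $U$. In that case either the left side is zero, or $U\cong M^*$ and a homomorphism is determined by its value on one nonzero vector.

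The group $H_2(M)_Q$ is a quotient of $(M\otimes M)_Q$, whose dual is $\Hom_{\bar Q}(M,M^*)$. So the first term of \eqref{eq:step} is at most $v$. By duality, the second term equals $\dim H^1(\bar Q,M^*)$. If $v=1$, this is at most $1$ by hypothesis. If $v\geq2$, let $D$ be the kernel of the action of $\bar Q$ on $M^*$. The inflation--restriction sequence, (S4) and \eqref{eq:homU} give
\[
\begin{aligned}
\dim H^1(\bar Q,M^*)&\leq\dim H^1(\bar Q/D,M^*)+\dim\Hom_{\bar Q}(D/D'D^2,M^*)\\
&\leq v+(h-v)\leq v+\tfrac12v(h-v).
\end{aligned}
\]
This proves \eqref{eq:step}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:all}}

\begin{proof}[Nilpotent groups]
Let $P$ be a $p$-group with $|P|>2$. Then
\[
\log_2|P|\leq6(\log_2|\Aut(P)|)^{4/3}.
\]
This follows from Theorem~\ref{thm:lower} if $|P|\geq p^2$, and from $p\leq(p-1)^2$ if $|P|=p$. The automorphism group of a nilpotent group is the product of those of its Sylow subgroups. Summing over these subgroups, we obtain $\log_2F_{\rm nil}(N)\leq6(\log_2N)^{4/3}+1$. For the reverse estimate, apply Theorem~\ref{thm:exist} with $p=2$, $a=\lfloor\log_2N\rfloor$ and $n=\lfloor a^{4/3}/81\rfloor$.
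\end{proof}

\begin{proof}[Arbitrary groups]
Put $L=\log_3N$. Apply Proposition~\ref{prop:super} with $p=3$ and the largest odd $w$ such that $4w3^w\leq N$. Since $w\sim L$, we obtain $\log_3F(N)\geq(\frac12-o(1))L^2$.

Conversely, write a finite group with at most $N$ automorphisms as $G\times G_1$, where $G_1$ is abelian and $G$ has no nontrivial abelian direct factor. Both factors have at most $N$ automorphisms. The abelian factor satisfies $|\Aut(G_1)|\geq\varphi(|G_1|)$ (see \cite{BW}), and $\varphi(k)\geq\sqrt{k/2}$ for all $k$. Hence $|G_1|\leq2N^2$.

Put $Z=Z(G)$, $Q=G/Z$ and $Y=Z\cap G'$. By (S5), the number $|\Hom(G/G',Z)|$ divides $|\Aut(G)|$, and so does $|Q|$. By \eqref{eq:hom} we have $|Z/Y|\leq N$, and hence $|G|\leq N^2|Y|$.

Write $|\Aut(G)|_p=p^{a_p}$ and $L_p=a_p\log_3p$, so that $\sum_pL_p\leq L$. By (H1) and (H2), the Sylow $p$-subgroup $Y_p$ of $Y$ is a quotient of the multiplier of a Sylow $p$-subgroup of $Q$. For odd $p$, (S1) therefore gives
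\[
\log_3|Y_p|\leq\tfrac12a_p^2\log_3p\leq\tfrac12L_p^2.
\]

Now consider $p=2$. If $G$ maps onto $(\Z/2\Z)^2$, then $2^{2d(Y_2)}$ divides $|\Hom(G/G',Z)|$, so $d(Y_2)\leq a_2/2$. By (S2), the exponent of $Y_2$ is at most $2^{a_2/2}$, and thus $\log_2|Y_2|\leq a_2^2/4$. If $G$ has no such quotient, then Lemma~\ref{lem:two} gives $\log_2|Y_2|\leq a_2^2/4+2a_2$. Since $\log_32>\frac12$, in both cases
\[
\log_3|Y_2|\leq\tfrac12L_2^2+2L_2.
\]
Summing over all primes gives $\log_3|Y|\leq\frac12L^2+2L$. Consequently,
\[
\log_3F(N)\leq\tfrac12L^2+6L+1.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{AY} J.~E. Adney and T. Yen, \emph{Automorphisms of a $p$-group}, Illinois J. Math. \textbf{9} (1965), 137--143.

\bibitem{AG} M. Aschbacher and R. Guralnick, \emph{Some applications of the first cohomology group}, J. Algebra \textbf{90} (1984), 446--460.

\bibitem{BW} J.~N. Bray and R.~A. Wilson, \emph{On the orders of automorphism groups of finite groups}, Bull. London Math. Soc. \textbf{37} (2005), 381--385.

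\bibitem{Brown} K.~S. Brown, \emph{Cohomology of Groups}, Springer, New York, 1982.

\bibitem{BE} M.~V.~D. Burmester and T. Exarchakos, \emph{The function $g(h)$ for which $|A(G)|_p\geq p^h$ whenever $|G|\geq p^{g(h)}$, $G$ a finite $p$-group}, Bull. Soc. Math. Gr\`ece (N.S.) \textbf{29} (1988). The bound is quoted here from \cite{GOR}.

\bibitem{Atlas} J.~H. Conway, R.~T. Curtis, S.~P. Norton, R.~A. Parker and R.~A. Wilson, \emph{Atlas of Finite Groups}, Oxford University Press, 1985.

\bibitem{DDMS} J.~D. Dixon, M.~P.~F. du Sautoy, A. Mann and D. Segal, \emph{Analytic Pro-$p$ Groups}, 2nd ed., Cambridge University Press, 1999.

\bibitem{GOR} Y. Gan, B. Omirov and J. Ruan, \emph{Lie algebras with only inner derivations and applications to finite $p$-groups}, arXiv:2605.04602 (2026).

\bibitem{GJ} J. Gonz\'alez-S\'anchez and A. Jaikin-Zapirain, \emph{Finite $p$-groups with small automorphism group}, Forum Math. Sigma \textbf{3} (2015), e7.

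\bibitem{Green} J.~A. Green, \emph{On the number of automorphisms of a finite group}, Proc. Roy. Soc. London Ser. A \textbf{237} (1956), 574--581.

\bibitem{HL} H. Heineken and H. Liebeck, \emph{The occurrence of finite groups in the automorphism group of nilpotent groups of class $2$}, Arch. Math. \textbf{25} (1974), 8--16.

\bibitem{Kar} G. Karpilovsky, \emph{The Schur Multiplier}, Oxford University Press, 1987.

\bibitem{Kou} E.~I. Khukhro and V.~D. Mazurov (eds.), \emph{Unsolved Problems in Group Theory. The Kourovka Notebook}, arXiv:1401.0300.

\bibitem{LN} W. Ledermann and B.~H. Neumann, \emph{On the order of the automorphism group of a finite group. I, II}, Proc. Roy. Soc. London Ser. A \textbf{233} (1956), 494--506; \textbf{235} (1956), 235--246.

\bibitem{Sam} B. Sambale, \emph{On a theorem of Ledermann and Neumann}, arXiv:1909.13220 (2019).

\end{thebibliography}

\end{document}
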